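\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Sy}{\mathcal S}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Instability of Arnold-stable flows in the maximum norm]{Nonlinear instability of Arnold-stable shear flows in the maximum norm of vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

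\begin{abstract}
We prove that plane Poiseuille flow in an infinite channel is a nonlinearly unstable solution of the two-dimensional Euler equation in the $L^\infty$ norm of vorticity. The same holds for every shear flow that satisfies Arnold's first or second stability theorem and either is symmetric or has different speeds at the two walls. The perturbations are smooth, compactly supported and arbitrarily small in $C^\alpha$ for any $\alpha<1$, and each of them also works in all sufficiently long periodic channels. For these flows, this answers negatively a question of Yudovich. The proof uses conformal maps to build exact long waves that carry fluid particles across the shear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

\subsection{Euler equation in a channel}
Fix $H>0$. Let $D_L=\T_L\times(0,H)$ be the channel of period $L$, and let $D_\infty=\R\times(0,H)$. An ideal fluid between impermeable walls is governed by
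\begin{equation}\label{euler}
\partial_t\omega+\mathbf v\cdot\nabla\omega=0,\qquad \mathbf v=\nabla^\perp\G\omega+\frac QH\mathbf e_1 .
\end{equation}
Here $\nabla^\perp=(\partial_y,-\partial_x)$, $\G$ is the Dirichlet inverse of $-\Delta$, and the constant $Q$ is the flux. The Green function of $D_\infty$ decays exponentially, so $\G$ acts on bounded functions, and solutions in $D_L$ are periodic solutions in $D_\infty$. By the classical theory, smooth data with bounded derivatives have a unique global smooth solution.

Every shear flow $(U(y),0)$ is steady, with vorticity $\bar\omega=-U'$. A change of $Q$ only translates a solution of \eqref{euler} in $x$, so it does not affect the distance from $\omega(t)$ to $\bar\omega$.

\subsection{Arnold's stability theorems and the endpoint $p=\infty$}
Suppose that $U$ is not constant and
\begin{equation}\label{arn}
-U''=G(y)(U-c),\qquad c\in\R,\quad G\in C^\infty([0,H]).
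\end{equation}
Arnold \cite{A1,A2} proved nonlinear stability in the $L^2$ norm of vorticity, for every period $L$, when
\begin{equation}\label{arn2}
G<0\ \text{ on }[0,H]\qquad\text{or}\qquad 0<G<\pi^2/H^2\ \text{ on }[0,H].
\end{equation}
These are his first and second theorems. The first includes all profiles with $U''\neq0$. For Poiseuille flow $U=y(H-y)$, the quantity $\|\omega(t)-\bar\omega\|_{L^2}$ is even constant in time. Burton \cite{Bu} developed a variational theory of stability in $L^p$. Building on it, Wang \cite{W} enlarged the range of the second theorem in $D_L$ and obtained stability in $L^p$ for all $1<p<\infty$.

None of these arguments applies to $p=\infty$, although bounded vorticity is the natural phase space of \eqref{euler}. The conservation laws keep most particles near their original streamlines. Stability in $L^\infty$ requires this of all particles, for all time. Whether it holds is a question of Yudovich \cite{Y}, discussed in \cite{DE,E}. Elgindi and Huang \cite[Question 1.8]{EH} recently stressed that no steady flow with non-constant vorticity is known to be stable in $L^\infty$.

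The known instability mechanisms do not decide the question. Exponentially growing modes lead to nonlinear instability \cite{BGS,G2}, but Arnold-stable flows have none. Shearing gives instability in norms that measure derivatives of the vorticity \cite{K,MSY}, but it does not by itself increase the amplitude of a perturbation. In $D_\infty$, Guo and Luo \cite{GL} proved an asymptotic stability theorem for bounded vorticity, based on the escape of vorticity to spatial infinity. It concerns the behavior as $t\to\infty$, whereas the question above asks for a uniform bound at all times.

\subsection{Main results}
Our result is stated for a class of profiles that contains those of Arnold.

\begin{definition}\label{defadm}
A function $u\in C^\infty([0,H])$ is \emph{admissible} if the following hold at every zero $y_*\in[0,H]$ of $u''$, with $c=u(y_*)$:
\begin{itemize}
\item[(A1)] the zero has finite order;
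\item[(A2)] $u'(y_*)\neq0$, and $u(y)\neq c$ for $y\neq y_*$;
\item[(A3)] the operator $-\partial_y^2+u''/(u-c)$ is positive definite on $H^1_0(0,H)$.
\end{itemize}
\end{definition}

Profiles without inflection points are admissible. For monotone profiles, (A3) is the strict form of the classical criterion for linear stability at all wavelengths \cite{RS,HMH}.

\begin{theorem}\label{thm1}
Let $U$ be admissible, with $U(0)\neq U(H)$. There is $c_0>0$ with the following property. For any $\alpha\in(0,1)$ and $\delta>0$, there exist $\varrho\in C_c^\infty(\R\times[0,H])$ and $t_*,L_0>0$ such that
\[\|\varrho\|_{C^\alpha}<\delta\]
and, for every $L\in[L_0,\infty]$, the solution of \eqref{euler} in $D_L$ with initial vorticity $\bar\omega+\varrho$ satisfies
\[\|\omega(t_*)-\bar\omega\|_{L^\infty(D_L)}>c_0 .\]
The conclusion also holds if $U(H-y)\equiv U(y)$ and the restriction of $U$ to $[0,H/2]$ satisfies the hypotheses.
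\end{theorem}

\begin{corollary}\label{cor1}
Let $U$ satisfy Arnold's conditions \eqref{arn}--\eqref{arn2}. Assume that $U(0)\neq U(H)$ or $U(H-y)\equiv U(y)$. Then the shear flow is nonlinearly unstable in $L^\infty(D_\infty)$, in the sense of Theorem \ref{thm1}. In particular, plane Poiseuille flow is unstable.
\end{corollary}

We are not aware of an earlier nonlinear instability result in this norm for a shear flow covered by Arnold's theorems.

\begin{remark}
Since $\omega$ is transported, the conclusion means that some fluid particles cross the channel by a distance that does not shrink with $\delta$. The length of the channel alone is not the cause. Couette flow has constant vorticity, and it is stable in $L^\infty(D_\infty)$.
\end{remark}

\begin{remark}
The support of $\varrho$ and the period $L_0$ grow as $\delta\to0$, and $\varrho$ is not claimed to be small in $L^2$. For periodic channels, we therefore prove that there is no $L^\infty$ stability estimate, with any modulus of continuity, that is uniform in the period. We do not settle Yudovich's question for a fixed period. Among the flows \eqref{arn}--\eqref{arn2}, we also leave open the non-symmetric ones with $U(0)=U(H)$.
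\end{remark}

\subsection{Outline of the proofs}
The instability takes place at very long horizontal scales. There \eqref{euler} is approximated by the hydrostatic Euler equations, in slow variables $(\tau,X)$, whose pressure $P$ does not depend on $y$. The argument has three parts.
\begin{itemize}
\item[(1)] We construct a rarefaction wave of amplitude $\nu\ll1$ for an auxiliary system. Its pressure gradient is about $\nu/\tau$ throughout a fan $|X|\lesssim\tau$. A particle inside the fan loses speed $\nu\log\tau$. Since the fan contains a fixed range of speeds, the loss continues until it is of order one.
\item[(2)] The Cauchy transform of a hydrostatic velocity profile satisfies a linear transport equation, whose solutions can be composed with holomorphic functions. We use this to convert the rarefaction wave into an exact hydrostatic flow with the same pressure, initially close to $U$. Its profiles develop inflection points, but a comparison of complex arguments shows that they stay admissible.
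\item[(3)] Admissibility yields a coercive quadratic functional, which shows that Euler solutions follow the hydrostatic flow for the required time.
\end{itemize}

Several ingredients have classical sources. The transported Cauchy transform comes from the theory of the Benney equations \cite{Be,Z,T}, and its link with conformal maps from \cite{GT}. The auxiliary system is a waterbag continuum, as in \cite{Bes}. The use of expansion as a damping follows \cite{GS}. The hydrostatic limit was justified for convex profiles in \cite{G1,Br,MW}, and a kinetic analogue under a spectral condition in \cite{HR}. We need to allow inflection points, and we give a proof adapted to our setting. It uses a slowly varying version of the quadratic forms of Barston \cite{Ba} and Hirota, Morrison and Hattori \cite{HMH}.

\subsection{Organization of this paper}
Section \ref{sec2} treats the long-wave limit. The rarefaction wave is built in Section \ref{sec3} and is turned into a hydrostatic flow in Section \ref{sec4}. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section \ref{sec5}. By scaling, we take $H=1$ from now on. We write $\HH$ for the open upper half-plane.

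\section{Admissible profiles and the long-wave limit}\label{sec2}

\subsection{The Cauchy transform of a profile}
For $u\in C^\infty([0,1])$, set
\[\chi_u(z)=\int_0^1\frac{dy}{z-u(y)},\qquad z\in\HH .\]
Suppose that $u$ takes the value $c$ only at one interior point, where $u'\neq0$. Near $c$, the image of Lebesgue measure under $u$ has the smooth density $f=1/|u'|\circ u^{-1}$. Hence $\chi_u$ is smooth up to the real axis near $c$, and $\im\chi_u=-\pi f$ there.

\begin{lemma}\label{lemchi}
Let $y_*$ be a zero of $u''$ at which {\rm(A2)} holds. If $y_*\in\{0,1\}$, then {\rm(A3)} holds. Otherwise $\chi_u'(c)$ is real, and {\rm(A3)} is equivalent to $\chi_u'(c)>0$.
\end{lemma}

\begin{proof}
By Sturm's theorem, (A3) holds exactly when a nontrivial solution of
\[\varphi''=\frac{u''}{u-c}\varphi\]
that vanishes at one endpoint has no other zero in $[0,1]$. If $y_*$ is an endpoint, $u-c$ is such a solution.

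Let $y_*$ be interior. Since $u''(y_*)=0$, the function $(u-c)^{-2}$ is a multiple of $(y-y_*)^{-2}$ plus a smooth function. Let $I(y)$ be the Hadamard finite part of $\int_0^y(u-c)^{-2}$. Then $\varphi=(u-c)I$ is a smooth solution. It vanishes at $0$ and nowhere in $(0,y_*]$. On $(y_*,1]$ the function $I$ increases from $-\infty$. So (A3) is equivalent to $I(1)<0$.

The substitution $v=u(y)$ near $y_*$ has no quadratic term, so it preserves the finite part. Thus $I(1)=-\re\chi_u'(c)$. Finally, $\im\chi_u'(c)=-\pi f'(c)=0$.
\end{proof}

\subsection{A symmetrizer}
Let $u$ and $m$ be smooth functions on $\overline{D_L}$, and put $\beta=u_{yy}$. Let $p_0,\dots,p_N$ be functions independent of $y$, and suppose that
\begin{equation}\label{div}
\Pi(u):=\sum_np_nu^n=m\beta .
\end{equation}
Define operators on $L^2(D_L)$ by
\[\A=u+\beta\G,\qquad \K_0=0,\qquad \K_{n+1}=\K_n\A+u^n\G,\qquad \Sy=m+\sum_np_n\K_n .\]
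By induction, $\A^n=u^n+\beta\K_n$, and $\K_n$ is the sum of all products
\[u^{i_0}\G\,\beta u^{i_1}\G\cdots\beta u^{i_{r-1}}\G\,u^{i_r},\qquad r\geq1,\quad r+i_0+\dots+i_r=n .\]
In particular $\K_n$ is self-adjoint. From \eqref{div} we get
\begin{equation}\label{alg}
\beta\Sy=\Pi(\A),\qquad \Sy\A=mu+\sum_np_n\K_{n+1}.
\end{equation}

Suppose now that $u=u(y)$ is admissible. Let $c_j$ be its values at the zeros of $\beta$, and let $n_j$ be the orders of these zeros. By (A1) and (A2), the polynomial $\Pi(c)=\pm\prod_j(c-c_j)^{n_j}$ satisfies \eqref{div} with a smooth $m>0$, for one choice of the sign.

\begin{lemma}\label{lemcoer}
With this choice, $\langle\Sy\theta,\theta\rangle\geq c_1\|\theta\|_{L^2(D_L)}^2$, where $c_1>0$ does not depend on $L$.
\end{lemma}

\begin{proof}
On the horizontal Fourier mode $k$, the operator $\G$ becomes $\G_k=(k^2-\partial_y^2)^{-1}$. Let $\A_k$ and $\Sy_k$ be the corresponding operators on $L^2(0,1)$. Then $\Sy_k$ is self-adjoint and $\Sy_k-m$ is compact. Moreover, $\Sy_k$ is norm continuous in $k\geq0$ and tends to $m$ as $k\to\infty$. The bottom of its spectrum is therefore continuous on $[0,\infty]$ and positive at $\infty$. It can vanish only if some $\Sy_k$ has a kernel.

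If $\Sy_k$ has a kernel, then so does $\Pi(\A_k)$, by \eqref{alg}. Hence $(\A_k-c_j)\theta=0$ for some $j$ and some $\theta\neq0$. The function $\varphi=\G_k\theta\in H^1_0$ is nonzero and solves
\[-\varphi''+k^2\varphi+\frac{\beta}{u-c_j}\varphi=0 .\]
This contradicts (A3).
\end{proof}

\subsection{The long-wave limit}
The hydrostatic Euler equations on $[0,S]\times\T_\ell\times[0,1]$ are
\begin{equation}\label{hyd}
u_\tau+uu_X+wu_y+P_X=0,\qquad u_X+w_y=0,\qquad w|_{y=0,1}=0,
\end{equation}
where $P=P(\tau,X)$ is periodic in $X$. For a smooth solution, the flux $Q=\int_0^1u\,dy$ is constant and $u_y$ is transported. Put $\Psi=\int_0^yu$, so that $w=-\Psi_X$. On $D_L$ with $L=\ell/\e$, define
\begin{equation}\label{app}
\omega^\e(t,x,y)=-(u_y+\e^2\Psi_{XX})(\e t,\e x,y).
\end{equation}
The velocity with vorticity $\omega^\e$ and flux $Q$ is $(u,\e w)$.

\begin{proposition}\label{proplim}
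Let $(u,w,P)$ be a smooth solution of \eqref{hyd} such that every profile $u(\tau,X,\cdot)$ is admissible. Let $\omega$ solve \eqref{euler} in $D_{\ell/\e}$ with flux $Q$ and $\omega(0)=\omega^\e(0)$. Then, for small $\e$,
\[\|\omega(t)-\omega^\e(t)\|_{L^2(D_{\ell/\e})}\leq C\e^{3/2},\qquad 0\leq t\leq S/\e .\]
\end{proposition}

\begin{proof}
All coefficients below are evaluated at $(\e t,\e x,y)$. Constants may depend on $u$, but not on $\e$. We write $\|\cdot\|$ for the $L^2$ norm.

\emph{Step 1: commutators.} The operator $\G$ is bounded from $L^2$ to $H^2$, and it commutes with $\partial_t$ and $\partial_x$. If $a=a(\e t,\e x)$ is smooth, then $[a,\G]=-\G(2a_x\partial_x+a_{xx})\G$. It follows that:
\begin{itemize}
\item[(a)] $\K_n:L^2\to H^1$ is bounded, and $[a,\K_n]:L^2\to H^1$ has norm $O(\e)$;
\item[(b)] $[\partial_t,\K_n]$ and $[\partial_x,\K_n]$ have norm $O(\e)$ on $L^2$.
\end{itemize}

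\emph{Step 2: a coercive symmetrizer.} We use the Malgrange preparation theorem \cite[Chapter IV]{GG}. It says that if a smooth function $F(a,v)$ vanishes to order exactly $n$ in $v$ at $(a_0,v_0)$, then locally $F$ is the product of a nonvanishing smooth function and a monic polynomial in $v$ of degree $n$, with coefficients smooth in $a$.

Fix $(\tau_0,X_0)$. Near each zero of $\beta(\tau_0,X_0,\cdot)$, use $v=u$ as a coordinate in place of $y$ and apply the theorem to $\beta$, extending $u$ smoothly past the boundary if necessary. Multiply the resulting polynomials. By (A2), this gives smooth $p_n(\tau,X)$ and $m>0$ satisfying \eqref{div} for $(\tau,X)$ near $(\tau_0,X_0)$ and all $y$. At $(\tau_0,X_0)$ they are the coefficients of Lemma \ref{lemcoer}.

Let $\Sy'$ be the associated operator, with its coefficients extended smoothly, and let $\Sy^0$ be the operator with coefficients frozen at $(\tau_0,X_0)$. Let $\vartheta(\tau,X)$ be a cutoff supported near that point. The difference $\Sy'-\Sy^0$ is a sum of products, each containing a factor that is small on the support of $\vartheta$. We can move $\vartheta$ through these products at a cost $O(\e)$. So, if the support is small enough, Lemma \ref{lemcoer} gives
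\[\langle\vartheta^2\Sy'\theta,\theta\rangle\geq\tfrac12c_1\|\vartheta\theta\|^2-C\e\|\theta\|^2 .\]
Now take a finite partition of unity $\sum\vartheta_j^2=1$ of this kind, and combine the local coefficients with weights $\vartheta_j^2$. Since \eqref{div} is linear in $(m,p_n)$, we obtain global coefficients satisfying \eqref{div}. For small $\e$, their operator $\Sy$ satisfies
\[C^{-1}\|\theta\|^2\leq\langle\Sy\theta,\theta\rangle\leq C\|\theta\|^2 .\]

\emph{Step 3: the energy estimate.} Let $\theta=\omega-\omega^\e$ and $\mathbf V=(0,\e w)+\nabla^\perp\G\theta$. The function $\omega^\e$ solves \eqref{euler} up to an error $O(\e^3)$, whose $L^2$ norm is $O(\e^{5/2})$. Also $\nabla\omega^\e=(0,-\beta)+O(\e)$. Hence
\begin{equation}\label{theq}
\partial_t\theta+\partial_x\A\theta+\operatorname{div}(\mathbf V\theta)=F,\qquad \|F\|\leq C\e\|\theta\|+C\e^{5/2}.
\end{equation}
The field $\mathbf V$ is tangent to the walls, and $\operatorname{div}\mathbf V=O(\e)$.

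Assume for the moment that $\|\theta\|\leq\e^{5/4}$. The maximum principle gives $\|\theta\|_{L^\infty}\leq C$. By elliptic estimates on unit boxes,
\[\|\nabla\G\theta\|_{L^\infty}\leq C(\|\theta\|_{L^{5/2}}+\|\theta\|)\leq C\|\theta\|^{4/5}\leq C\e .\]
Thus $\|\mathbf V\|_{L^\infty}\leq C\e$. For $\mathcal E=\langle\Sy\theta,\theta\rangle$, fact (b) gives
\[\frac{d\mathcal E}{dt}=\langle(\Sy+\Sy^*)\theta,\partial_t\theta\rangle+O(\e)\|\theta\|^2 .\]
We insert \eqref{theq} and treat its terms in turn.

By (a) and \eqref{alg}, both $\Sy$ and $\Sy\A$ differ from their adjoints by operators of norm $O(\e)$ from $L^2$ to $H^1$. Their commutators with $\partial_x$ are $O(\e)$ on $L^2$. Therefore, up to errors $O(\e)\|\theta\|^2$,
\[\langle(\Sy+\Sy^*)\theta,\partial_x\A\theta\rangle\approx2\langle\theta,\partial_x\Sy\A\theta\rangle=-2\langle\partial_x\theta,\Sy\A\theta\rangle\approx-2\langle\partial_x\Sy\A\theta,\theta\rangle .\]
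The second and fourth expressions are opposite, so all four are $O(\e)\|\theta\|^2$.

For the transport term, we have
\[2\int m\theta\operatorname{div}(\mathbf V\theta)=\int(m\operatorname{div}\mathbf V-\mathbf V\cdot\nabla m)\theta^2=O(\e)\|\theta\|^2 .\]
The operator $\Sy+\Sy^*-2m$ maps $L^2$ to $H^1$, so its contribution is also $O(\e)\|\theta\|^2$, after one integration by parts. Altogether,
\[\frac{d\mathcal E}{dt}\leq C\e\mathcal E+C\e^{5/2}\sqrt{\mathcal E},\qquad\mathcal E(0)=0 .\]
It follows that $\|\theta\|\leq C\e^{3/2}$ for $t\leq S/\e$. For small $\e$ this improves the assumed bound, and a continuity argument completes the proof.
\end{proof}

\section{A rarefaction wave}\label{sec3}

\subsection{A system of contours}
Let $I$ be a finite disjoint union of compact intervals, let $\mu$ be a probability measure on $I$, and let $\nu>0$. We consider functions $b(\tau,X,s)$, with $X\in\T_\ell$ and $s\in I$, that satisfy
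\begin{equation}\label{cont}
b_\tau+bb_X+P_X=0,\qquad P=\nu\int_Ib\,d\mu(s).
\end{equation}
For fixed $s$, we call the graph of $b$ a \emph{contour}. A solution of $\ddot X=-P_X(\tau,X)$ is called a \emph{path}. Paths are the characteristics of \eqref{cont}, and along them the slope $r=b_X$ satisfies
\begin{equation}\label{ric}
\dot r=-r^2-P_{XX}.
\end{equation}

\begin{lemma}\label{lemloc}
Smooth initial data have a unique smooth solution of \eqref{cont}, which continues as long as $b_X$ is bounded. Suppose that it exists on $[0,S]$, and let $\mu'$ be another probability measure on $I$. For small $\eta>0$, the solution $b^\eta$ with the same data and the measure $\mu_\eta=(1-\eta)\mu+\eta\mu'$ exists on $[0,S]$. Moreover, $b^\eta\to b$ in $C^\infty$ as $\eta\to0$.
\end{lemma}

\begin{proof}
The system is symmetric hyperbolic with values in $L^2(\mu)$. The coupling term drops out of the energy estimates, because
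\[\iint\partial_X^{n+1}P\,\partial_X^nb\,dX\,d\mu=\nu^{-1}\int\partial_X^{n+1}P\,\partial_X^nP\,dX=0 .\]
Let $E_n=\int\|b\|_{H^n}^2d\mu$. Moser's commutator estimate gives $\dot E_n\leq C_n\|b_X\|_\infty E_n$. By \eqref{ric}, $\frac{d}{d\tau}\|b_X\|_\infty\leq\|b_X\|^2_\infty+C\sqrt{E_3}$. These estimates close locally in time, and the usual iteration gives existence and uniqueness. While $b_X$ is bounded, they also bound all derivatives of $P$. The method of characteristics then gives smoothness in $(\tau,X,s)$.

The difference $d=b^\eta-b$ solves
\[d_\tau+(b+d)d_X+b_Xd+\nu\partial_X\!\int d\,d\mu_\eta=O(\eta),\]
where the right side is $O(\eta)$ in every $H^n$. As long as $|d_X|\leq1$, the same energy estimate gives $\int\|d\|_{H^n}^2d\mu_\eta=O(\eta^2)$ for each $n$. So the pressures converge with all their $X$-derivatives. By characteristics, $d\to0$ in $C^\infty$, which also closes the assumption $|d_X|\leq1$.
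\end{proof}

In what follows, $\mu$ has a smooth density that vanishes near the endpoints of $I$, and $b_s>0$ initially. The latter property persists, since $\partial_\tau b_s+\partial_X(bb_s)=0$. Hence the image of $\mu$ under $s\mapsto b(\tau,X,s)$ has a smooth, compactly supported density $\rho(\tau,X,\cdot)$. Define
\begin{equation}\label{defphi}
\phi(\tau,X,z)=z-\nu\int\log(z-v)\,\rho(\tau,X,v)\,dv,\qquad z\in\overline\HH .
\end{equation}
This function is smooth, and holomorphic for $z\in\HH$. For real $v$,
\begin{equation}\label{imphi}
\im\phi=-\pi\nu\int_v^\infty\rho,\qquad\im\phi_z=\pi\nu\rho\geq0 .
\end{equation}
Writing $\phi=z-\nu\int\log(z-b)\,d\mu$, we find
\begin{equation}\label{tr}
\phi_\tau+z\phi_X-P_X\phi_z=\nu\int\frac{b_\tau+bb_X+P_X}{z-b}\,d\mu+\nu\int b_X\,d\mu-P_X=0 .
\end{equation}
In particular, $\phi(\tau,X(\tau),\dot X(\tau))$ is constant along every path. The goal of this section is the following.

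\begin{proposition}\label{propseed}
There are absolute constants $\kappa_0,C>0$ with the following property. For every small $\nu$, there is a smooth solution of \eqref{cont} on some $[0,S]\times\T_\ell\times I$, with $|b|<3$, such that:
\begin{itemize}
\item[(i)] $\phi_z(\tau,X,v)\neq0$ for all $(\tau,X)$ and all real $v$;
\item[(ii)] $|\phi-v|\leq C\nu\log(1/\nu)$ and $|\phi_z|\leq C$ for $\tau=0$ and $|v|\leq9$;
\item[(iii)] $\int_0^S\|P_X\|_{L^\infty}d\tau<1/10$;
\item[(iv)] some path satisfies $\dot X(0)=-\nu$ and $\dot X(S)<-\kappa_0$.
\end{itemize}
\end{proposition}

\subsection{The fan}
Let $\kappa>0$ be a small absolute constant, to be fixed in Lemma \ref{lemfan}, and let $\nu\ll\kappa$. For $\xi\in\T_{2\pi/\nu}$, put
\[\gamma=\cos\nu\xi,\qquad\lambda_0=e^{\kappa(1-\gamma)/\nu},\qquad\lambda=\lambda_0+\tau\gamma,\qquad1+S=e^{\kappa/(4\nu)} .\]
Where $\gamma\leq1/2$, we have $\lambda_0\geq(1+S)^2$. So for $0\leq\tau\leq S$,
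\begin{equation}\label{lam1}
\lambda\geq\tfrac12\max\{\lambda_0,1+\tau\}\ \text{ everywhere},\qquad\lambda\geq\tfrac12(1+S)^2\ \text{ where }\gamma\leq\tfrac12 .
\end{equation}
Since $\partial_\xi\log\lambda_0=\kappa\sin\nu\xi$, we also have
\begin{equation}\label{lam2}
|\partial_\xi^j\lambda|\leq C\kappa\lambda,\qquad|\partial_\xi^j\gamma|\leq\kappa,\qquad1\leq j\leq5 .
\end{equation}
The formula
\[X=\nu\int_0^\xi\lambda_0+\tau\sin\nu\xi\]
gives $X_\xi=\nu\lambda>0$. It therefore makes $\xi$ a coordinate on $\T_\ell$, where $\ell=\nu\int_0^{2\pi/\nu}\lambda_0$.

Take $I=[0,1]$ and a fixed measure $\mu$ as above. A bar denotes the $\mu$-average. Under the substitution
\[b=\sin\nu\xi+\nu(\zeta-1),\]
the system \eqref{cont} becomes, in the variables $(\tau,\xi,s)$,
\begin{equation}\label{zeq}
\zeta_\tau+\lambda^{-1}\big[(\zeta-1)\zeta_\xi+\bar\zeta_\xi+\gamma\zeta\big]=0 .
\end{equation}
We choose the initial data $\zeta|_{\tau=0}=\kappa^2s$. The last term in \eqref{zeq} is a damping where $\gamma\geq1/2$. Elsewhere $\lambda$ is so large that almost nothing happens before time $S$.

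\begin{lemma}\label{lemfan}
If $\kappa$ is small enough, the solution exists on $[0,S]$, and $|\partial_\xi^j\zeta|\leq\kappa$ for $0\leq j\leq3$. Moreover,
\begin{equation}\label{fan}
|b|\leq1+2\nu,\qquad|b_X|\leq\frac2\lambda,\qquad\int_0^S\|P_X\|_{L^\infty}d\tau\leq\kappa,\qquad|P_{XX}|\leq\frac1{16\lambda^2},
\end{equation}
and Proposition \ref{propseed}{\rm(iv)} holds with $\kappa_0=\kappa/20$.
\end{lemma}

\begin{proof}
Assume the bound on $\zeta$ on some interval $[0,S']\subset[0,S]$. We will improve it. Fix $\xi_0$ and put $\varpi=e^{-\kappa\operatorname{dist}(\xi,\xi_0)}$. For $n\leq5$ and each $s$, let
\[N_n=\sum_{j\leq n}\int\varpi|\partial_\xi^j\zeta|^2d\xi,\qquad M_n=\sum_{j\leq n}\int\frac\varpi\lambda|\partial_\xi^j\zeta|^2d\xi .\]
Apply $\partial_\xi^j$ to \eqref{zeq}, multiply by $\varpi\partial_\xi^j\zeta$, and integrate.

The top-order transport term is $O(\kappa)M_n$ after an integration by parts. Apart from the coupling term, each commutator term has one of two forms. Either it contains a derivative of $\lambda$ or $\gamma$, or it contains two derivatives of $\zeta$ whose orders add up to at most $6$, so that one of them is bounded by $\kappa$. By \eqref{lam2}, these terms are also $O(\kappa)M_n$. By \eqref{lam1}, $\gamma/\lambda\geq1/(2\lambda)-3(1+S)^{-2}$. Thus
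\begin{equation}\label{en}
\frac12\dot N_n+\frac12M_n+\sum_{j\leq n}\int\varpi\,\partial_\xi^j\zeta\,\partial_\xi^j(\lambda^{-1}\bar\zeta_\xi)\,d\xi\leq C\kappa M_n+\frac{3N_n}{(1+S)^2}.
\end{equation}

Take $n=5$ and average over $s$. In the coupling term, $\zeta$ is then replaced by $\bar\zeta$, and an integration by parts bounds this term by $C\kappa\overline{M_5}$. Since $N_5(0)\leq2\kappa^3$, Gronwall's inequality gives, for small $\kappa$,
\[\overline{N_5}(\tau)+\int_0^\tau\overline{M_5}\leq C\kappa^3 .\]
Next take $n=4$ and fix $s$. The coupling term is at most $C(M_4\overline{M_5})^{1/2}$, so \eqref{en} gives $N_4\leq C\kappa^3$. By Sobolev embedding near the arbitrary point $\xi_0$, we get $|\partial_\xi^j\zeta|\leq C\kappa^{3/2}\leq\kappa/2$ for $j\leq3$. Continuity and Lemma \ref{lemloc} now give the solution and the bound on all of $[0,S]$.

The estimates \eqref{fan} follow, for small $\kappa$, from \eqref{lam1}, \eqref{lam2} and the identities
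\[b_X=\frac{\gamma+\zeta_\xi}\lambda,\qquad P_X=\nu\,\overline{b_X},\qquad P_{XX}=\frac1\lambda\partial_\xi\frac{\gamma+\bar\zeta_\xi}\lambda .\]

Finally, consider the path that starts at $\xi=0$ on the contour $s=0$. Its initial speed is $-\nu$, and along it $\dot\xi=(\zeta-1)/\lambda$. By \eqref{lam1}, $0\leq-\xi\leq4\log(1+\tau)$. Hence $\lambda_0\leq e^{\kappa|\xi|}\leq1+\tau$ and $\lambda\leq2(1+\tau)$ along the path. This gives the opposite bound $-\xi\geq\frac14\log(1+\tau)$. Therefore $-\nu\xi(S)\in[\kappa/16,\kappa]$, and $\dot X(S)\leq-\sin(\kappa/16)<-\kappa/20$.
\end{proof}

From now on $\kappa<1/20$ is fixed. The solution just constructed has all the properties in Proposition \ref{propseed} except possibly (i). By \eqref{imphi}, $\phi_z$ can vanish only where $\rho=0$. We remove these zeros by adding contours of very small weight.

\subsection{Additional contours}
\begin{lemma}\label{lemtail}
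Let $P$ be the pressure from Lemma \ref{lemfan}. Let $\tau_0\in[0,S]$, $X_0\in\T_\ell$ and $|v_0|\leq5/4$. Then the equation $\tilde b_\tau+\tilde b\tilde b_X+P_X=0$ has a smooth solution on $[0,S]\times\T_\ell$ with $|\tilde b|\leq5/2$ and $\tilde b(\tau_0,X_0)=v_0$.
\end{lemma}

\begin{proof}
The path with position $X_0$ and speed $v_0$ at time $\tau_0$ starts from some $(X_1,v_1)$ with $|v_1|\leq4/3$. We need initial data $\tilde b_0$ with $\tilde b_0(X_1)=v_1$, such that no solution of \eqref{ric} with $r(0)=\tilde b_0'(X)$ tends to $-\infty$ by time $S$.

Let $R=\re\phi$. For $9/8\leq|v|\leq3$, \eqref{fan} gives
\[|R-v|+|R_v-1|\leq C\nu,\qquad|R_X|\leq C\nu/\lambda .\]
So for $7/4\leq|a|\leq2$, the equation $R=a$ defines a smooth function $v=b^a(\tau,X)$. By \eqref{tr}, $b^a$ solves the equation in the statement. Using a fixed cutoff in $v$, define $\tilde R(X,v)$ for $|v|\leq3$ so that it equals $v$ when $|v|\leq4/3$ and equals $R(0,X,v)$ when $|v|\geq3/2$. It obeys the same bounds as $R$.

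At $\tau=0$, the set $\{\gamma\leq0\}$ has $X$-length at least $\pi(1+S)^4$. Choose an arc $J$ of length $(1+S)^2$ in this set, with $X_1\notin J$. Let $a:\T_\ell\to[-2,2]$ be a smooth function with the following properties:
\begin{itemize}
\item it decreases from $2$ to $-2$ on $J$, with $|a'|\leq5(1+S)^{-2}$;
\item it is nondecreasing outside $J$, and $a(X_1)=v_1$;
\item it is very steep at the points outside $J$ where $|a|\leq7/4$.
\end{itemize}
Define $\tilde b_0$ by $\tilde R(X,\tilde b_0(X))=a(X)$. There are three cases for the starting point $X$.

\emph{Case 1: $X\notin J$ and $|a(X)|\leq7/4$.} By the choice of $a$, we may assume $r(0)\geq1/2$. Since $|P_{XX}|\leq\frac14(1+\tau)^{-2}$, the function $\frac1{2(1+\tau)}$ is a subsolution of \eqref{ric}. So $r$ stays positive.

\emph{Case 2: $X\notin J$ and $|a(X)|\geq7/4$.} The path lies on the graph of $b^a$, where $a=a(X)$. Since $a'\geq0$, we have $r(0)\geq b^a_X(0,X)$. Along the path, $b_X^a$ is a bounded solution of \eqref{ric}. So $r\geq b^a_X$ at all times.

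\emph{Case 3: $X\in J$.} Here $|r(0)|\leq C(1+S)^{-2}$. Along the path, $\nu|\dot\xi|\leq4/\lambda$. By \eqref{lam1}, the path stays in $\{\gamma\leq1/2\}$, where $|P_{XX}|\leq(1+S)^{-4}$. A continuity argument in \eqref{ric} gives $|r|\leq\frac1{4(1+S)}$ on $[0,S]$.

So the characteristics do not cross, and $\tilde b$ is smooth. Finally, $|\tilde b|\leq2+C\nu+\kappa\leq5/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propseed}]
Start from the solution of Lemma \ref{lemfan}. At $\tau=0$, its density $\rho$ is a fixed bump rescaled to width $\kappa^2\nu$, which gives (ii). Properties (iii) and (iv) were proved above, and $|\phi_z-1|\leq C\nu$ for $|v|\geq5/4$.

Let $\tilde b$ be as in Lemma \ref{lemtail}. For small $|s|$, the solution with initial value $\tilde b_0+s$ is also smooth on $[0,S]$ and is less than $3$ in absolute value. It has positive $s$-derivative, so these solutions fill a neighborhood of the graph of $\tilde b$. Finitely many such families cover the compact set
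\[[0,S]\times\T_\ell\times[-5/4,5/4].\]
Add their parameter intervals to $I$, and extend $\mu$ by zero. This does not change $P$, so we still have a solution of \eqref{cont}.

Let $\mu'$ be a probability measure on the new intervals, with a smooth density that vanishes near their endpoints. Choose it positive on open subintervals whose contours still cover the compact set. Apply Lemma \ref{lemloc} with $\eta$ small. The new density $\rho$ is positive for $|v|\leq5/4$, so $\phi_z\neq0$ there, by \eqref{imphi}. All the other properties persist by continuity.
\end{proof}

\section{Conformal maps and hydrostatic flows}\label{sec4}

Let $U$ be admissible, with $U(0)\neq U(1)$. There is an interval of speeds each of which is attained exactly once, at an interior point where $U'U''\neq0$. If $U''$ has no zero, take speeds strictly between $U(0)$ and $U(1)$. Otherwise take speeds near the value of $U$ at a zero of $U''$, and use (A1) and (A2).

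Galilean transformations, time rescalings, and reflections in $x$ and $y$ preserve the problem. So we may assume that
\begin{equation}\label{band}
\text{each speed in $[-8,8]$ is attained once, at an interior point where }U'>0>U'' .
\end{equation}
On $[-8,8]$, the density $f_U=1/U'\circ U^{-1}$ then satisfies $f_U'>0$. Equivalently,
\begin{equation}\label{sign}
\im\chi_U'<0\quad\text{on }[-8,8].
\end{equation}

\begin{proposition}\label{prophyd}
There are $c_0,C>0$, depending only on $U$, with the following property. For every small $\nu$, the system \eqref{hyd} has a smooth solution, all of whose profiles are admissible, such that
\begin{equation}\label{init}
\|u_y(0)-U'\|_{L^\infty}\leq C\nu\log(1/\nu),\qquad\|u_{yy}(0)\|_{L^\infty}\leq C,
\end{equation}
\begin{equation}\label{final}
\|u_y(S)-U'\|_{L^\infty}>4c_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $P$ and $\phi$ be given by Proposition \ref{propseed}. Constants do not depend on $\nu$, and we abbreviate $\nu'=\nu\log(1/\nu)$.

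\emph{Step 1: a holomorphic self-map of the half-plane.} Fix a smooth probability density $\rho_*$ supported in $(4,5)$, and define $\phi_*(z)$ by \eqref{defphi} with $\rho_*$ in place of $\rho$. Then $|\phi_*'-1|\leq C\nu$ on $\overline\HH$. So $\phi_*$ maps $\overline\HH$ diffeomorphically onto the closed region $\Omega$ above the graph $\phi_*(\R)$. By \eqref{imphi}, this graph has height $-\pi\nu$ to the left of $\phi_*(4)$ and height $0$ to the right of $\phi_*(5)$, and it rises monotonically in between.

We claim that $\phi(\tau,X,\cdot)$ takes values in $\Omega$. Since $\phi$ is constant along paths, properties (ii) and (iii) give
\[|\phi-v|\leq1/5\quad\text{for }|v|\leq8 .\]
We also have $|\phi-\phi_*|\leq C\nu$ for $|v|\geq6$. Hence, for $v\leq3$, the point $\phi(v)$ lies to the left of $\phi_*(4)$ and has height at least $-\pi\nu$. For $v\geq3$ it is real. In both cases $\phi(v)\in\Omega$, and $\phi(v)\in\partial\Omega$ when $|v|\geq6$.

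On $\overline\HH$ the map $\phi$ is proper, and on $\HH$ it is open. So $\phi(\HH)\setminus\Omega$ is both open and closed in the connected set $\mathbb C\setminus\Omega$. It is not the whole of that set, because $\im\phi\geq-\pi\nu$. It is therefore empty, and the claim follows.

We can now define
\[h=\phi_*^{-1}\circ\phi:\ \overline\HH\to\overline\HH .\]
This map is smooth, is holomorphic in $\HH$, and solves the transport equation \eqref{tr}. At infinity, $h=z+O(1/z)$. On the real axis:
\begin{itemize}
\item[(a)] for $|v|\geq6$, $h$ is real and $|h-v|+|h_z-1|\leq C\nu$;
\item[(b)] for $|v|\leq7$, we have $|h-v|\leq1/4$, $0\leq\im h\leq C\nu$, and $h_z=\phi_z/\phi_*'(h)\neq0$;
\item[(c)] at $\tau=0$, we have $|h-v|\leq C\nu'$ and $|h_z|\leq C$.
\end{itemize}

\emph{Step 2: the hydrostatic flow.} Put
\[\chi=\chi_U\circ h,\qquad f=-\pi^{-1}\im\chi\quad\text{for }|v|\leq7 .\]
Both functions solve \eqref{tr}. By (b), $f$ is smooth and $f\geq C^{-1}$.

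Let $\tilde h=v+\vartheta(v)(h-v)$, where $\vartheta$ is a fixed cutoff that vanishes for $|v|\leq6$ and equals $1$ for $|v|\geq25/4$. By (a), $\tilde h$ is a diffeomorphism of $\R$, within $C\nu$ of the identity in $C^1$. For $\sigma\in[0,1]$, define
\[V(\tau,X,\sigma)=\tilde h^{-1}(U(\sigma)),\qquad
A(\tau,X,\sigma)=\begin{cases}1/h_z(V)&\text{where }|V|>13/2,\\ f(V)V_\sigma&\text{where }|V|<7.\end{cases}\]
We call these two regions outer and inner. On their overlap $f=f_U\circ h$, so the two formulas agree. By \eqref{band}, $V_\sigma>0$ in the inner region, and $\sigma=0,1$ belong to the outer region. In particular, $A$ is smooth and positive.

The function $\chi$ is holomorphic in $\HH$ and has negative imaginary part there. At infinity, $\chi=z^{-1}+z^{-2}\int_0^1U+O(z^{-3})$. By the Herglotz representation, $\chi$ is the Cauchy transform of a probability measure, which we find by Stieltjes inversion.

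On $(-7,7)$ this measure has density $f$. Near a real point with $|v|>13/2$, the map $h$ extends by reflection to a local biholomorphism. For $V$ near that point,
\[\frac1{h(z)-h(V)}-\frac1{h_z(V)(z-V)}\]
is holomorphic in $z$ and real on the real axis. So there the measure is the image of $d\sigma/h_z(V)$ under $V$. We conclude that
\begin{equation}\label{rep}
\chi(z)=\int_0^1\frac{A\,d\sigma}{z-V},\qquad\int_0^1A\,d\sigma=1,\qquad\int_0^1VA\,d\sigma=\int_0^1U .
\end{equation}

In the outer region, $h(\tau,X,V)=U(\sigma)$. Hence \eqref{tr} and its $z$-derivative give
\[V_\tau+VV_X+P_X=0,\qquad A_\tau+(AV)_X=0 .\]
Set $W=0$ in the outer region, and $W=-(V_\tau+VV_X+P_X)/V_\sigma$ in the inner region. Then $W$ is smooth, and the vector field
\[\mathcal D=\partial_\tau+V\partial_X+W\partial_\sigma\]
satisfies $\mathcal DV=-P_X$. It also preserves the measure $A\,d\tau\,dX\,d\sigma$. In the outer region this is the equation for $A$. In the inner region it is the transport equation for $f$, written in the coordinates $(\tau,X,\sigma)$.

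Now change variables to $y=\int_0^\sigma A$, which ranges over $[0,1]$ by \eqref{rep}. Set $u=V$ and $w=\mathcal Dy$. In the new variables $\mathcal D=\partial_\tau+u\partial_X+w\partial_y$. This field preserves Lebesgue measure and is tangent to the walls. So $(u,w,P)$ solves \eqref{hyd}, and $\chi_u=\chi$. Moreover,
\begin{equation}\label{uy}
\begin{aligned}
u_y&=U'(\sigma),&u_{yy}&=U''(\sigma)/A&&\text{in the outer region},\\
u_y&=1/f(u),&u_{yy}&=-f_v(u)/f(u)^3&&\text{in the inner region}.
\end{aligned}
\end{equation}

\emph{Step 3: the initial and final states.} At $\tau=0$, (c) gives $f=f_U+O(\nu')$ and $|f_v|\leq C$. Hence $A=1+O(\nu')$ and $y=\sigma+O(\nu')$. Together with \eqref{uy}, this proves \eqref{init}.

Define $y_0$ and $y_0'$ by $U(y_0)=0$ and $U(y_0')=-\kappa_0/2$, and put
\[4c_0=\min\left\{\frac{\kappa_0}4,\ \frac{U'(y_0')-U'(y_0)}2\right\}>0 .\]
Along the path in Proposition \ref{propseed}(iv), $f$ keeps its initial value $f_U(0)+O(\nu')$. So at time $S$ there is a point $(X_1,y_1)$ where
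\[-1/5\leq u\leq-\kappa_0,\qquad u_y=U'(y_0)+O(\nu').\]
Suppose that \eqref{final} fails. By \eqref{rep}, $u-U$ has zero mean in $y$, so $|u-U|\leq4c_0\leq\kappa_0/4$ at time $S$. Then $-1\leq U(y_1)\leq-\kappa_0/2$, and \eqref{band} gives
\[U'(y_1)\geq U'(y_0')\geq U'(y_0)+8c_0 .\]
Thus $|u_y-U'|\geq8c_0-C\nu'>4c_0$ at $(X_1,y_1)$, a contradiction.

\emph{Step 4: conditions {\rm(A2)} and {\rm(A3)}.} By \eqref{uy}, the zeros of $u_{yy}$ in the outer region correspond to zeros of $U''$ of the same order. They satisfy (A2), because $V$ is an increasing function of $U$. At an interior zero of this kind, with speed $c$,
\[\chi_u'(c)=\chi_U'(h(c))\,h_z(c)>0 .\]
So (A3) holds at all outer zeros, by Lemma \ref{lemchi}.

In the inner region, (A2) follows from \eqref{band}. On the real axis we have
\[\chi_u'=\frac{\chi_U'(h)}{\phi_*'(h)}\cdot\phi_z .\]
For small $\nu$, the first factor has argument in $(-\pi,0)$, by \eqref{sign} and (b). The second factor is nonzero, by Proposition \ref{propseed}(i), and its argument lies in $[0,\pi]$, by \eqref{imphi}. So $\chi_u'$ never lies in $(-\infty,0]$. At a zero of $u_{yy}$ it is real, and therefore positive. Lemma \ref{lemchi} gives (A3).

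\emph{Step 5: condition {\rm(A1)}.} It remains to arrange that the zeros of $f_v$ have finite order. We do this by an arbitrarily small change of $U$, keeping $h$ fixed.

Let $Z$ be the zero set of $f_v$ in $[0,S]\times\T_\ell\times[-7,7]$. Then $\im h>0$ on $Z$. Indeed, at a point where $\im h=0$, the function $\im h$ has a minimum in $v$. So $h_z$ is real and nonzero there, and $f_v=h_zf_U'(h)\neq0$.

At a point of $Z$, consider the linear map
\[g\longmapsto\left(\partial_v^i\,\im\int\frac{g(s)\,ds}{h(\tau,X,v)-s}\right)_{i=1}^4\in\R^4,\]
defined on the functions $g\in C_c^\infty(-8,8)$ with zero mean. This map is onto. Otherwise some nontrivial combination $\sum_{i=1}^4\alpha_i\partial_v^i\im(h-s)^{-1}$ would be constant for $s\in(-8,8)$. But this combination is a rational function of $s$ with a pole at $h$, since $h_z\neq0$ and $h\neq\bar h$.

By compactness, there are $g_1,\dots,g_N$ whose images span $\R^4$ at every point of a neighborhood $O$ of $Z$. For small $a\in\R^N$, let $U_a$ be the profile obtained by replacing $f_U$ with $f_U+\sum a_jg_j$. It is smooth, agrees with $U$ where $|U|\geq8$, and tends to $U$ in $C^\infty$ as $a\to0$. For small $a$ it is admissible and satisfies \eqref{band}.

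Let $f^a$ be the function of Step 2 for $U_a$. For small $a$, the zeros of $f^a_v$ lie in $O$. The four equations $\partial_v^if^a=0$, $1\leq i\leq4$, define a submanifold of $O\times\R^N$ of dimension $N-1$. Its projection to $\R^N$ has measure zero. Choose a small $a$ outside this projection. Then every zero of $f_v^a$ has order at most three.

Steps 2 and 4 apply to $U_a$, so all profiles of the resulting flow are admissible. By continuity in $a$, the estimates \eqref{init} and \eqref{final}, which compare with the original $U$, remain valid after doubling $C$.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor1}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: a periodic solution.} Let $u$ be given by Proposition \ref{prophyd}, and let $\omega^\e$ and $\omega$ be as in Proposition \ref{proplim}. Put $\varrho_0=\omega(0)-\bar\omega$ and $t_*=S/\e$. If $\e$ is small enough in terms of $\nu$, then \eqref{app} and \eqref{init} give
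\[\|\varrho_0\|_{L^\infty}\leq C\nu\log(1/\nu),\qquad\|\nabla\varrho_0\|_{L^\infty}\leq C,\]
with $C$ independent of $\nu$. By interpolation, we can choose $\nu$ so that every function satisfying these bounds with $2C$ in place of $C$ has $C^\alpha$ norm less than $\delta$.

By \eqref{final}, $|u_y(S)-U'|>4c_0$ on some rectangle in the $(X,y)$ plane. For small $\e$, the corresponding set in the $(x,y)$ plane contains a rectangle $B$ of length one whose height does not depend on $\e$. Proposition \ref{proplim} allows us to fix $\e$ so that
\begin{equation}\label{box}
\|\omega(t_*)-\bar\omega\|_{L^2(B)}>3c_0|B|^{1/2}.
\end{equation}

\emph{Step 2: localization.} Regard $\omega$ as a solution in $D_\infty$. Let $\vartheta$ be a cutoff that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. For large $R$, put $\varrho=\vartheta(x/R)\varrho_0$. Then $\|\varrho\|_{C^\alpha}<\delta$.

For $4R\leq L\leq\infty$, let $\tilde\omega$ be the solution in $D_L$ with initial vorticity $\bar\omega+\varrho$ and the same flux as $\omega$. Regard it also as a solution in $D_\infty$. Its velocity $\tilde{\mathbf v}$ is bounded independently of $R$ and $L$. The difference $\theta=\tilde\omega-\omega$ satisfies
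\[\partial_t\theta+\tilde{\mathbf v}\cdot\nabla\theta=-\nabla^\perp\G\theta\cdot\nabla\omega ,\]
and $\nabla\omega$ is bounded on $[0,t_*]$.

Let $\varphi=\G\theta$. Multiply $-\Delta\varphi=\theta$ by $e^{-|x|}\varphi$, and use the Poincar\'e inequality $\int_0^1\varphi^2dy\leq\pi^{-2}\int_0^1\varphi_y^2dy$. This gives
\[\int e^{-|x|}|\nabla\G\theta|^2\leq C\int e^{-|x|}\theta^2 .\]
Since $\theta(0)$ is bounded and vanishes for $|x|\leq R$, Gronwall's inequality yields
\[\int e^{-|x|}\theta(t_*)^2\leq Ce^{-R},\]
with $C$ independent of $R$ and $L$. For large $R$, \eqref{box} therefore implies $\|\tilde\omega(t_*)-\bar\omega\|_{L^\infty}>c_0$. This proves the first assertion, with $L_0=4R$.

\emph{Step 3: symmetric flows.} Apply the construction in the half channel $0<y<1/2$. Near the wall $y=1/2$ we are in the outer region of Section \ref{sec4}, where $V$ and $A$ are smooth functions of $(\tau,X,U(\sigma))$. Since $U$ is even about this wall, so are $V$ and $A$. Hence $u$ has a smooth even extension, and $\varrho$ has a smooth odd extension. The odd extension of a solution in the half channel solves \eqref{euler} in the full channel. By uniqueness, it is the solution with the extended data, and the conclusion follows.
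\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By \eqref{arn} and \eqref{arn2}, the zeros of $U''$ are those of $U-c$. They are simple, by uniqueness for the differential equation \eqref{arn}. The operator $-\partial_y^2-G$ is positive definite on $H^1_0(0,1)$. By Sturm's theorem, $U-c$ therefore has at most one zero in $[0,1]$. Since $U''/(U-c)=-G$, the profile $U$ is admissible. This settles the case $U(0)\neq U(1)$.

If $U$ is symmetric, a single zero of $U-c$ would have to lie at $y=1/2$, where $U'=0$. This is impossible, so $U''$ does not vanish. The restriction of $U$ to $[0,1/2]$ is then admissible and strictly monotone, and the last assertion of Theorem \ref{thm1} applies.
\end{proof}

\end{document}
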